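\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Conventions}

\newcommand{\T}{\mathscr F}
\newcommand{\f}{\mathbf f}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\HH}{\mathsf H}
\newcommand{\vv}{\mathbf v}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Mbar}{\overline M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\lla}{\Big\langle\!\!\Big\langle}
\newcommand{\rra}{\Big\rangle\!\!\Big\rangle}

\numberwithin{equation}{section}
\begin{document}

\title[A finite formula for ordinary flops]{Gromov--Witten Classes under Ordinary Flops:\\ A finite formula of optimal length}
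\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Lee, Lin, Qu and Wang, an ordinary $P^r$ flop preserves the big quantum ring up to analytic continuation. We replace the continuation by a \emph{finite binomial identity} between Gromov--Witten classes. It holds in every genus and curve class, over any smooth base, and with no splitting assumption. In particular, each invariant of the flop is an explicit finite linear combination of invariants of the original variety.

The length of the identity bounds the order of the pole met by the continuation. We give this length in closed form and show that it is optimal for every $r$ and every genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X\dashrightarrow X'$ be an ordinary $P^r$ flop over a smooth base $S$, with flopped curve class $\ell$ and graph correspondence $\T$. The main theorem of Lee--Lin--Wang \cite{II} states that, for flops of splitting type, $\T$ identifies the big quantum rings after analytic continuation in $q^\ell$. With Qu they removed the splitting assumption \cite{III}. Earlier work treated threefolds \cite{LR} and the case $S=\mathrm{pt}$ \cite{LLW}, the latter also in all genera \cite{ILLW}. There are more recent versions for quantum $\mathscr D$ modules \cite{GYY} and, when $S=\mathrm{pt}$, for descendants \cite{CT}.

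Beyond dimension three, analytic continuation compares two infinite series, and by itself it does not express an invariant of $X'$ through finitely many invariants of $X$. For that one needs a bound on the order of the pole at $q^\ell=(-1)^{r+1}$. Gonz\'alez and Woodward \cite{GW} found that genus zero wall-crossing terms for crepant variations of GIT quotients are polynomial in the degree. D\"anzer and Schuler \cite{DS} bounded the pole for multiples of $\ell$ in $\mathrm{Tot}\,\OO_{P^r}(-1)^{r+1}$, under two specializations of the equivariant parameters.

In this paper we prove an optimal bound for all ordinary flops, all genera and all curve classes. The analytic continuation in higher genus is proved along the way.

\begin{conventions}
The varieties $X,X'$ are smooth and projective. The extremal contraction $\pi:X\to\bar X$ is onto a projective variety. Its exceptional locus $i:Z\subset X$ is a bundle $\bar\pi:Z=P_S(F)\to S$, and $N_{Z/X}=\OO(-1)\otimes F'$, where $F,F'$ have rank $r+1\ge2$. Primes denote the corresponding objects for $X'$. We put
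\[
c=c_1(F)+c_1(F'),\qquad \ep=(-1)^{r+1}.
\]
Curve classes are numerical. Cohomology has complex coefficients and includes odd classes, with the usual signs understood. Degrees are complex degrees, so they may be half-integers.
\end{conventions}

\subsection{Outline of the contents}

\subsubsection{The finite formula}
For $\alpha\in H(X)$, write $\alpha|_Z$ as a polynomial $\alpha_S$ of degree at most $r$ in $c_1(\OO_Z(1))$ with coefficients in $H(S)$. Let $k(\alpha)\in\{0,\dots,r\}$ be the degree of this polynomial, with $k(\alpha)=0$ if it vanishes.

For an irreducible curve $C\subset\bar X$ and an effective class $a\in N_1(\bar X)$ put
\[
w(C)=\begin{cases}\max(r-1,\,-c.C)& C\subset S,\\ r-1& C\not\subset S,\end{cases}
\qquad
\delta(a)=\max_{\sum_j[C_j]=a}\ \sum_j w(C_j).
\]
Repetitions among the $C_j$ are allowed, and $\delta(0)=0$. The function $\delta$ is superadditive and grows at most linearly. It is at least $r-1$ when $a\ne0$.

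Let $\Omega^X_{g,\beta}(\alpha)$ be the Gromov--Witten class with insertions $\alpha=(\alpha_1,\dots,\alpha_n)$, defined in \S\ref{s:classes}. It determines the numerical invariant, the class on $\Mbar_{g,n}$, and hence all ancestor invariants. The reader may substitute any of these in the next theorem.

\begin{theorem}[Finite flop formula]\label{main}
Consider any ordinary $P^r$ flop. Let $\beta\in N_1(X)$ have effective image $a=\pi_*\beta$, and assume $2g-2+n>0$ if $a=0$. Put
\begin{equation}\label{N}
N=\max\Big(0,\ 2r(g-1)+\sum_{i=1}^nk(\alpha_i)+\delta(a)\Big).
\end{equation}
Then
\begin{equation}\label{finite}
\sum_{j=0}^N(-1)^{rj}\binom Nj\,\Omega^X_{g,\beta-j\ell}(\alpha)
=\sum_{j=0}^N(-1)^{rj}\binom Nj\,\Omega^{X'}_{g,\T(\beta-j\ell)}(\T\alpha).
\end{equation}
Equivalently, the series $\sum_dx^d\,\Omega^X_{g,\beta+d\ell}(\alpha)$ and $\sum_dx^d\,\Omega^{X'}_{g,\T(\beta+d\ell)}(\T\alpha)$ are the expansions at $0$ and at $\infty$ of one Laurent polynomial divided by $(1-\ep x)^N$.
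\end{theorem}

The case $g=0$, with the value of $N$ forgotten, gives the main theorems of \cite{II,III}. By \eqref{finite}, the difference of the coefficients of $x^d$ in the two series is $\ep^d$ times a polynomial in $d$ of degree less than $N$. Lagrange interpolation gives the first part of the following corollary. The second part is the case $\delta=0$.

\begin{corollary}
{\rm(1)} Choose $d_0$ such that $\T(\beta+d\ell)$ is not effective for $d\ge d_0$. Then
\[
\Omega^{X'}_{g,\T\beta}(\T\alpha)=\Omega^X_{g,\beta}(\alpha)
-\sum_{j=0}^{N-1}\ep^{d_0+j}\,\Omega^X_{g,\beta+(d_0+j)\ell}(\alpha)\prod_{\substack{0\le i<N\\ i\ne j}}\frac{d_0+i}{i-j}.
\]
{\rm(2)} If $r=1$ and $c$ is nef, the pole has order at most $\max(0,2g-2+n)$, uniformly in the curve class.
\end{corollary}

No term of \eqref{N} can be lowered.

\begin{theorem}[Optimality]\label{sharp}
Fix integers $e\ge r\ge1$, $g\ge0$, $d_2\ge0$ and $k_1,\dots,k_n\in\{0,\dots,r\}$. There is a split $P^r$ flop over a projective space, with $c=c_1(\OO(-e))$, having the following property. For all large $d_1$ there are a class $a$ with $\delta(a)=ed_1+(r-1)d_2$, and insertions on which $k$ takes the values $k_1,\dots,k_n,0,\dots,0$, such that the pole has order exactly $N$.
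\end{theorem}

This is optimality of a bound valid for all flops and all Gromov--Witten classes. An individual series may have a smaller pole.

\subsubsection{The master space and its Birkhoff factorization}
After some estimates on extremal functions in \S\ref{s:ext}, we construct in \S\ref{s:master} a projective manifold $M$ with a $\C^\times$ action whose fixed locus is $X\sqcup X'\sqcup S$. For a fixed class in $\bar X$, the Gromov--Witten classes of $M$ are Laurent polynomials. In \S\ref{s:BF} we write them as sums over graphs, in terms of the classes of $X,X',S$ and a Birkhoff factor $B$. An involution of the parameters fixes the classes of $M$ and exchanges $X$ with $X'$. This gives the analytic continuation.

\subsubsection{The order of the pole and the end of the proof}
In \S\ref{s:pole} we give the equivariant parameter the weight of a double pole. With this convention $B$ is bounded, and \eqref{N} is the resulting bound on the graphs that have a vertex on $S$. Some of these graphs contain a vertex on $X$ of full genus and class. They are handled by a second induction, on a filtration of $H(X)$.

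Up to that point we assume that some line bundle has degree one on $\ell$. In \S\ref{s:gerbe} we remove the assumption by using an orbifold master space. Theorem \ref{sharp} is proved in \S\ref{s:ex}.

\begin{remark}
Several ideas are borrowed. Master spaces are due to Thaddeus \cite{Th}, and were applied to genus zero wall-crossing in \cite{GW,GYY}. The graph sum is Givental's, in the form given in \cite{CGT}; see \cite{Ja} for a version with cycles. Combining it with stationary phase follows Brown \cite{Br} and Iritani \cite{Ir}. Chang, Guo, You and Zhang \cite{CGYZ} use a master space to determine the conifold singularity of the quintic. On ordinary flops we use only the results on $\T$ and on the extremal ray from \cite{LLW,I}.
\end{remark}

\section{Extremal functions}\label{s:ext}

This section fixes notation and treats genus zero curves contracted by $\pi$.

\subsection{Gromov--Witten classes over $\bar X$}\label{s:classes}
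Let $\fM_{g,n,a}$ be Costello's stack \cite{Co}. It parametrizes connected nodal marked curves with an effective class of $\bar X$ on each component, of sum $a$, such that the components of class zero are stable. These stacks have gluing maps, forgetful maps and $\psi$ classes, and $\fM_{g,n,0}=\Mbar_{g,n}$. For a projective manifold $Y$ over $\bar X$ and a class $\beta$ with image $a$, set
\[
\Omega^Y_{g,\beta}(\alpha)=\mathrm{st}_*\Big(\prod\mathrm{ev}_i^*\alpha_i\cap[\Mbar_{g,n}(Y,\beta)]^{vir}\Big)\in H_*(\fM_{g,n,a}).
\]
We use ordinary homology, the dual of cohomology, so every morphism has a push-forward. The map $\mathrm{st}$ factors through $\Mbar_{g,n}(\bar X,a)$.

We call the part $g=0$, $a=0$ of the theory \emph{extremal}. Until \S\ref{s:ex}, quantum products $*_\tau$ and double brackets are extremal. Let $\eta^{-1}=\sum T_\mu\otimes T^\mu$ be the inverse of the Poincar\'e pairing, and let
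\[
L^Y_\tau(z)\alpha=\alpha+\sum_\mu\lla\alpha,\frac{T_\mu}{z-\psi}\rra_\tau T^\mu
\]
be the fundamental solution. We omit $\tau$ when it is zero.

\emph{Until \S\ref{s:gerbe}, we assume that there is a line bundle on $X$ whose class $h$ satisfies $h.\ell=1$.} Subtracting the pullback of a sufficiently ample class of $\bar X$, we make $h'=-\T h$ ample. We normalize $F,F'$ so that $h|_Z=c_1(\OO_Z(1))$, which changes neither $c$ nor $k$. Put
\[
\Omega^X_{g,a}=\sum_{\beta\mapsto a}x^{h.\beta}\,\Omega^X_{g,\beta},\qquad
\Omega^{X'}_{g,a}=\sum_{\beta'\mapsto a}x'^{\,h'.\beta'}\,\Omega^{X'}_{g,\beta'}.
\]
Write
\[
t=1-\ep x,\qquad \f=x/t,\qquad \iota=i_*\bar\pi^*:H(S)\to H(X),\qquad \rho=\bar\pi_*i^*:H(X)\to H(S).
\]
Thus $\rho\alpha$ is the coefficient of degree $r$ in $\alpha_S$, and $\rho$ is adjoint to $\iota$. We use two facts from \cite{LLW} and \cite[\S\S1--2]{I}. First, the two-point extremal invariants give
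\begin{equation}\label{hstar}
h*\alpha=h\alpha+\f\,\iota\rho\alpha .
\end{equation}
Second, $\T$ is an isometry, and it identifies the extremal big quantum products of $X$ and $X'$ under $x'=1/x$.

\subsection{Weights}
Let $\Lambda=\C[x^{\pm1},t^{-1}]$. The \emph{weight} of an element of $\Lambda$ is the order of its pole at $t=0$; it is negative at a zero. We give $\alpha\in H(X)$ the weight $k(\alpha)$, and we give weight zero to classes on $S$ and on $\fM_{g,n,a}$. Weights add in products. The weight of a vector or tensor is the largest weight of its terms in a basis adapted to $k$. A multilinear map has weight at most $m$ if it raises the total weight by at most $m$. For example, the cup product has weight at most $0$, and $\eta^{-1}_X$ has weight at most $2r$.

To a genus zero class we attach the \emph{operation} $\alpha\mapsto\sum_\mu\Omega_{0,a}(\alpha,T_\mu)T^\mu$.

\begin{lemma}\label{l:ext}
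The part of $\Omega^X_{0,0}$ of positive degree in $x$ has coefficients in $\Lambda$ and weight at most $-2r$. The extremal operations have weight at most $0$.
\end{lemma}

\begin{proof}
The second assertion follows from the first and the two examples above. We start with numerical invariants. For $\gamma_i\in H(Z)$ and $n\ge3$, let $Q_n(\gamma_1,\dots,\gamma_n)\in H(S)[\![x]\!]$ be the series of fiber integrals over $S$ of \cite[\S2.1]{I}, summed over positive degrees. It is $H(S)$-multilinear, and it vanishes if some $\gamma_i=1$. Moreover
\begin{equation}\label{div}
Q_3(h,\gamma,\gamma')=\f\,\bar\pi_*\gamma\,\bar\pi_*\gamma',\qquad Q_{n+1}(h,\dots)=x\p_xQ_n(\dots).
\end{equation}
We show that $Q_n(h^{k_1},\dots,h^{k_n})$ has weight at most $\sum k_i-2r$ for $k_i\le r$, by induction on $n$ and then on $k_1=\min k_i$.

Suppose $k_1\ge1$. Put $\gamma_1=h^{k_1-1}$ and $\gamma_i=h^{k_i}$ for $i>1$. The WDVV equation says that
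\[
Q_n(h\gamma_1,\gamma_2,\gamma_3,\dots)+Q_n(h,\gamma_1,\gamma_2\gamma_3,\dots)+\sum Q(h,\gamma_1,\dots,\cdot)\,Q(\cdot,\gamma_2,\gamma_3,\dots)
\]
is symmetric in $\gamma_1,\gamma_2$. The two dots receive the relative diagonal of $Z/S$ times $e(N_{Z/X})$, a tensor of weight at most $2r$. Factors containing the distinguished $h$ are bounded by \eqref{div}, because $x\p_x$ has weight at most one. We also have $Q_3(h,\gamma_1,\cdot)=0$. Apart from the desired term, every remaining factor has fewer than $n$ entries or has $\gamma_1$ as an entry. This completes the induction.

A class on $\Mbar_{0,n}$ is determined by its integrals over boundary strata. Each integral is a tree of numerical invariants. In a term of positive degree, take a vertex of positive degree as the root. It has weight at most $-2r$, and the other vertices act by operations of weight at most $0$.
\end{proof}

\section{The master space}\label{s:master}

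We construct $M$ and solve its extremal quantum differential equation. Only dimension counts are needed, so $F$ and $F'$ may be arbitrary.

\subsection{Geometry}
Let $P\to X$ be the projective completion of $\OO(h)$, with $\C^\times$ scaling the fibers. Denote the equivariant parameter by $\la$. The copy of $Z$ in the section at infinity has normal bundle $\OO(-1)\otimes(F'\oplus\OO)$. Blow it up to get $\hat M$, and contract the exceptional divisor $P(F)\times_SP(F'\oplus\OO)$ onto its second factor. The result is a manifold $M$ over $\bar X$.

Outside $S$, the map $M\to\bar X$ is a $P^1$ bundle. The preimage of $S$ is the union of
\[
W_+=P(F\oplus\OO),\qquad W_-=P(F'\oplus\OO).
\]
These meet transversally along a copy of $S$, and each has normal bundle $\OO(-1)^{r+1}$ along its fibers. The fixed components are $X$, $X'$ and $S$. We have $W_+\cap X=Z$ and $W_-\cap X'=Z'$, while $W_+\cap X'$ and $W_-\cap X$ are empty.

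Let $U=[X]$ and $V=[X']$ be the equivariant divisor classes. Then $K_M+U+V$ comes from $\bar X$, and $U+V$ is ample over $\bar X$. Thus $M$ is projective. Starting from $(X',h')$ gives the same $M$ with the inverse action, since the two models agree in codimension one and have the same relatively ample class.

Let $f_i,f_i'$ be the Chern roots of $F,F'$, and put $A(\HH)=\prod(\HH+f_i)$ and $A'(\HH)=\prod(f'_i-\HH)$. The normal bundles of $X$, $X'$, $S$ have Euler classes $\la+h$, $h'-\la$ and $A(-\la)A'(-\la)$.

For $\alpha\in H(X)$, let $j\alpha$ be its pullback to $\hat M$, pushed forward to $M$. For $\gamma\in H(S)$, let $\Theta_\pm\gamma$ be its pullback to $W_\pm$, pushed forward to $M$.

\begin{lemma}\label{l:classical}
The restrictions to $(X,X',S)$ are
\[
j\alpha\mapsto(\alpha,\T\alpha,\alpha_S(-\la)),\quad
\Theta_+\gamma\mapsto(\iota\gamma,0,A'(-\la)\gamma),\quad
\Theta_-\gamma\mapsto(0,\iota'\gamma,A(-\la)\gamma).
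\]
Moreover
\[
(U-V-\la)j\alpha=j(h\alpha)+\Theta_-\rho\alpha,\qquad \Theta_+=\ep\Theta_-+j\iota,\qquad j'\T=j .
\]
\end{lemma}

\begin{proof}
Among the restrictions only $j\alpha|_S$ needs a computation. The fixed locus of $\hat M$ above $S$ is $Z$. Localization gives $A(-\la)\,\bar\pi_*\big(\alpha|_Z/(-\la-h)\big)=\alpha_S(-\la)$.

In each of the first two identities, the difference of the two sides vanishes on $X$ and $S$, and its restriction $\phi$ to $X'$ is independent of $\la$. Its pairing with $j\alpha'$ is $\int_{X'}\phi\,\T\alpha'/(h'-\la)$. This is both polynomial in $\la$ and $O(1/\la)$, so $\phi=0$. In the third identity, the difference vanishes on $X$ and $X'$ and has degree at most $r$ in $\la$ on $S$. Pairing with $\Theta_+\gamma$ shows in the same way that it is zero.
\end{proof}

In particular $\T\iota=-\ep\iota'$. After inverting $\la$, the maps $j$, $\Theta_-$ and $Vj$ identify $H(X)\oplus H(S)\oplus H(X)$ with the equivariant cohomology of $M$.

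We count a curve class $\beta$ of $M$ with the monomial $q^bq'^{b'}$, where $b=U.\beta$ and $b'=V.\beta$. Let $\Omega^M_{g,a}$ be the resulting equivariant series.

\begin{lemma}\label{l:poly}
For fixed insertions, $\Omega^M_{g,a}$ is a polynomial in $q^{\pm1},q'^{\pm1},\la$.
\end{lemma}

\begin{proof}
Both $U$ and $V$ become nef after adding a class from $\bar X$. Hence $b,b'$ are bounded below. The virtual dimension is $b+b'$ plus a constant. The push-forward to $\Mbar_{g,n}(\bar X,a)$, on which the action is trivial, therefore vanishes when $b+b'$ is large.
\end{proof}

\subsection{The differential system}

\begin{lemma}\label{l:quantum}
In the extremal small quantum ring of $M$,
\begin{gather*}
U*j\alpha=Uj\alpha,\qquad V*j\alpha=Vj\alpha,\qquad V*(Uj\alpha)=qq'j\alpha,\\
U*\Theta_-\gamma=q\,\Theta_+\gamma,\qquad V*\Theta_+\gamma=q'\,\Theta_-\gamma .
\end{gather*}
\end{lemma}

\begin{proof}
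Two-pointed curves of degree $(b,b')$ define a class of dimension $\dim M-1+b+b'$ on $M\times_{\bar X}M$. This space has one component $\Pi$ of dimension $\dim M+1$, the closure of the part outside $S$. Its part over $S$ has dimension $\dim M$. If $b'=0$ the class lies on $P_+=W_+\times_SW_+$, and if $b=0$ it lies on $P_-=W_-\times_SW_-$. So only the degrees $(1,0)$, $(0,1)$, $(1,1)$ contribute. In each case there is one unobstructed curve through two general points. Thus
\[
U*{}=U+qP_++qq'\Pi,\qquad V*{}=V+q'P_-+qq'\Pi .
\]

The push-forward of $j\alpha|_{W_\pm}$ to $S$ is $O(1/\la)$ by localization, so $P_\pm j\alpha=0$. Transversality gives $P_\pm\Theta_\mp=\Theta_\pm$. Disjointness gives $P_-(Uj\alpha)=0$ and $UV=U\Theta_-=V\Theta_+=0$.

The restriction of $\Pi$ to $X\times M$ is the image of $\hat M$. Hence $\Pi(Uj\alpha)=j\alpha$, and by symmetry $\Pi(Vj\alpha)=j\alpha$. Next, $\Pi\Theta_\pm\gamma$ is $\gamma$ times a cycle of dimension $\dim S+r+2$ on $W_+\cup W_-$, so it vanishes. Finally $\int_Mj\alpha\, j\alpha'=O(1/\la)$ is zero. Since $\Pi$ is self-adjoint, $\Pi j\alpha$ is orthogonal to all $Uj\alpha'$, $Vj\alpha'$ and $\Theta_-\gamma$. These span after inverting $\la$, so $\Pi j\alpha=0$.
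\end{proof}

Put $I(\phi)=q^{U/z}q'^{V/z}L^M(z)\phi$ and
\[
D=zq\p_q,\qquad D'=zq'\p_{q'},\qquad \HH=D-D'-\la .
\]
The divisor equation gives $DI(\phi)=I(U*\phi)$ and $D'I(\phi)=I(V*\phi)$. Therefore
\begin{equation}\label{system}
\begin{aligned}
\HH I(j\alpha)&=I(j(h\alpha))+I(\Theta_-\rho\alpha),& DD'I(j\alpha)&=qq'I(j\alpha),\\
DI(\Theta_-\gamma)&=qI(\Theta_+\gamma),& D'I(\Theta_+\gamma)&=q'I(\Theta_-\gamma).
\end{aligned}
\end{equation}

To solve this system we use Stirling's series
\[
G(y)=\exp\Big(\frac{y\log y-y}{z}+\frac{\log y}2+\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\frac{z^{2k-1}}{y^{2k-1}}\Big),
\]
which satisfies $G(y)=yG(y-z)$. For a fixed component $Y$, let $\Delta_Y$ be the product of the $G(y)$ over the equivariant Chern roots $y$ of $N_{Y/M}$.

Let $\phi$ be a combination of classes $j\alpha$ and $\Theta_-\gamma$. Define a vector $\phi_X$ and a polynomial $\phi_S$ linearly by
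\[
(j\alpha)_X=\alpha,\quad(\Theta_-\gamma)_X=\f\,\iota\gamma,\qquad (j\alpha)_S=\alpha_S,\quad(\Theta_-\gamma)_S=A\gamma .
\]
Write $L^X\phi_X=\sum_{d\ge0}x^dI_d(\phi)$.

\begin{lemma}\label{l:solve}
On each fixed component, a solution of \eqref{system} of the form $q^{U/z}q'^{V/z}$ times a power series in $q,q'$ is determined by its constant term. We have
\begin{align}
\Delta_X^{-1}I(\phi)|_X&=\sum_{d\ge0}K(h+dz)I_d(\phi),\qquad
K(y)=\sum_{b\ge0}\frac{q^{(\la+y)/z+b}\,q'^b}{G(\la+y+bz)\,b!\,z^b},\label{IX}\\
\Delta_S^{-1}I(\phi)|_S&=\frac{\phi_S(\HH)}{\prod_iG(\HH+f_i)\,G(f_i'-\HH)}\,e^{(q+q')/z}.\label{IS}
\end{align}
The formula on $X'$ is symmetric to \eqref{IX}.
\end{lemma}

\begin{proof}
Let $J$ be a lowest coefficient of the difference of two solutions, in degree $(b,b')\ne(0,0)$. Then
\[
(U+bz)(V+b'z)J(j\alpha)=(U+bz)J(\Theta_-\gamma)=(V+b'z)J(\Theta_+\gamma)=0 .
\]
On a fixed component, each of $U+bz$ and $V+b'z$ is zero or invertible over $\C(\la,z)$, and they are not both zero. If both are invertible then $J=0$. Otherwise $J\Theta_-=0$ or $J\Theta_+=0$. The first equation of \eqref{system} then equates an invertible multiple of $J(j\alpha)$ with $J(j(h\alpha))$ or with $J(j(h\alpha-\ep\iota\rho\alpha))$. Descending induction on $\deg\alpha$ gives $J=0$.

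The right sides of \eqref{IX} and \eqref{IS} have the correct constant terms. For \eqref{IX}, the system follows term by term from \eqref{hstar} and from $I_d(\Theta_-\gamma)=I_{d-1}(\Theta_+\gamma)$, which is the identity $\f=x(1+\ep\f)$. For \eqref{IS}, it follows from $G(y)=yG(y-z)$ and $(\Theta_+\gamma)_S=A'\gamma$.
\end{proof}

\section{Birkhoff factorization}\label{s:BF}

In this section we express $\Omega^M$ through the fixed components and deduce the analytic continuation. Rational functions of $z$ are expanded at $z=0$.

\subsection{The graph sum}
Given $\tau_Y\in H(Y)$ and $\mathbf T_Y(\psi)\in\psi H(Y)[\![\psi]\!]$, the \emph{vertex classes} of $Y$ are obtained from $\Omega^Y$ in two steps. First add any number of markings carrying $\tau_Y$ and forget them. Then do the same with $\mathbf T_Y(\psi)$. In both steps, divide by the factorial of the number of added markings.

\begin{proposition}\label{p:graph}
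For each fixed component $Y$ there is a unique factorization
\[
\Delta_Y^{-1}L^M(z)\phi|_Y=L^Y_{\tau_Y}(z)B_Y(z)\phi
\]
with $B_Y$ a power series in $z$. Put $B=\bigoplus B_Y$ and $\eta=\bigoplus\eta_Y$. Then $\Omega^M_{g,a}(\phi_1,\dots,\phi_n)$ is the sum over stable graphs $\Gamma$ for $\fM_{g,n,a}$, with vertices labeled by fixed components, of $1/|\mathrm{Aut}\,\Gamma|$ times the class glued from the following data:
\begin{itemize}
\item at a vertex, the vertex class for $\tau_Y$ and $\mathbf T_Y=\psi(1-B_Y(-\psi)1)$;
\item at the $i$-th leg, $B(-\psi)\phi_i$;
\item at an edge, the tensor $E\eta^{-1}$, where $E=\big(1-B(-\psi)B(\psi')^{-1}\big)/(\psi+\psi')$.
\end{itemize}
The same holds for $M^\circ=M\setminus X'$, whose classes are defined by localization.
\end{proposition}

\begin{proof}
We follow \cite[\S\S2--3]{CGT}. The only pieces that are evaluated numerically are those contracted by $\mathrm{st}$. This is why the formula holds for classes, and why only extremal invariants enter $B$.

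\emph{Localization.} Consider a fixed stable map. A component that is not mapped into the fixed locus covers an orbit closure. It has class zero in $\bar X$ and at most two special points, so $\mathrm{st}$ contracts it. Take as vertices those connected components of the preimage of the fixed locus that $\mathrm{st}$ does not contract. The rest of the curve consists of extremal tails, legs and chains. Where such a piece meets a vertex, the smoothing weight of the node is nonzero. So the terms of the localization formula \cite{GP} factor at these nodes, whether or not the orbits are isolated.

We obtain a sum over stable graphs. Its vertices are the classes of $Y$ twisted by the inverse Euler class of $N_{Y/M}$. They carry descendant insertions: any number of tails $\mathbf t(\psi)$, a vector $\mathbf l(\psi)\phi_i$ for each leg, and a tensor $\mathbf e(\psi,\psi')$ for each edge. Using twisted double brackets at $\mathbf t$, put
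\begin{align*}
\mathcal S\vv&=\vv(z)+\sum\lla\vv(\psi),\frac{T_\mu}{-z-\psi}\rra T^\mu,\\
\mathcal W&=\sum\lla\frac{T_\mu}{-z-\psi},\frac{T_\nu}{-z'-\psi}\rra T^\mu\otimes T^\nu .
\end{align*}
Cutting the extremal one- and two-point functions of $M$ in the same way gives, on the fixed locus,
\begin{equation}\label{three}
\begin{gathered}
-zL^M(-z)1=-z+\mathbf t(z)+\sum\lla\frac{T_\mu}{-z-\psi}\rra T^\mu,\\
L^M(-z)\phi=\mathcal S(\mathbf l\phi),\qquad \mathcal W^M=\mathcal W+(\mathcal S\otimes\mathcal S)\mathbf e .
\end{gathered}
\end{equation}

\emph{Passage to ancestors.} We use the comparison of descendants and ancestors \cite{KM}, \cite[Appendix 2]{CG}. There is a point $\tau$ such that, for the twisted solution $L=L_\tau$ and the twisted pairing,
\[
\mathcal S\vv=L(-z)[L(-z)^{-1}\vv]_+,\qquad \mathcal W=\frac{1-L(-z)\otimes L(-z')}{z+z'}\,\eta^{-1}.
\]
The formula for $\mathcal W$ also holds for $M$. The difference between a descendant class and the class $\psi$ from $\fM_{g,n,a}$ is the divisor where the marking lies on a contracted extremal tree. Splitting along these divisors replaces an insertion $\vv$ by $[L(-z)^{-1}\vv]_+$ at $z=\psi$. It replaces the tails by insertions of $\tau$ and of $z+[L(-z)^{-1}(\mathbf t-z)]_+$.

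By \eqref{three}, $B=L^{-1}L^M$ is a power series in $z$, and the legs and tails take the stated form. The edge becomes
\[
\frac{\eta^{-1}-B(-\psi)\otimes B(-\psi')\,\eta_M^{-1}}{\psi+\psi'} .
\]
This is $E\eta^{-1}$, because $B(-z)^*B(z)=1$. We have proved the formula with twisted vertices and without $\Delta_Y$.

\emph{Removal of the twist.} Apply the Grothendieck--Riemann--Roch formula that underlies quantum Riemann--Roch \cite{CG}; it is an identity of classes. The term of $\log\Delta_Y$ proportional to $1/z$ shifts $\tau$. Remove this term from $\Delta_Y(-z)^{-1}$ and call the result $R(z)$. Exponentiating the formula writes each twisted class as a sum, over prestable graphs, of untwisted classes. The legs carry $R(\psi)$, the tails carry $\psi(1-R(\psi))$, and the edges carry
\[
\mathbf e_0(\psi,\psi')=\frac{\eta^{-1}-R(\psi)\otimes R(\psi')\,\eta_{tw}^{-1}}{\psi+\psi'} .
\]
Summing the contracted trees and chains again produces data $\mathbf t,\mathbf l,\mathbf e$. The identity
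\[
\frac{R(\psi)\otimes R(z)\,\eta_{tw}^{-1}}{-z-\psi}=\frac{\eta^{-1}}{-z-\psi}+\mathbf e_0(\psi,z)
\]
shows that \eqref{three} holds with $R(z)L^{tw}(-z)$ in place of $L^M(-z)$, and with $\mathcal W^M$ replaced by $(R\otimes R)\mathcal W^{tw}+\mathbf e_0$. So the passage to ancestors applies once more.

Finally, substituting one such graph sum into another multiplies the operators $B$ \cite[\S2]{PPZ}. Uniqueness follows from $L_\tau=1+O(1/z)$ and $L_\tau1=1+\tau/z+\cdots$.
\end{proof}

We use the proposition in a normalized form. Suppose that
\begin{equation}\label{normal}
\Delta_Y^{-1}I(\phi)|_Y=e^{(c_Y+d_Y)/z}\,\kappa_Y^{-1/2}\,L^Y_{\tau_Y}B_Y\phi ,
\end{equation}
where $c_Y,\kappa_Y$ are scalars, $d_Y$ is a divisor class, and a curve class $\beta$ of $Y$ is counted with $e^{d_Y.\beta}$. By the string, divisor and dilaton equations we may use these $\tau_Y$ and $B_Y$ in the graph sum. A vertex of genus $g$ then carries a factor $\kappa_Y^{g-1}$, and $\eta^{-1}$ becomes $\bigoplus\kappa_Y\eta_Y^{-1}$.

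\subsection{Computation of the factorization}
Introduce variables $x,x'$ by
\[
u=\frac{\la}{1+xx'},\qquad v=-xx'u,\qquad q=xu,\qquad q'=-x'u .
\]
Then $u-v=\la$ and $uv=qq'$. Put
\[
\sigma=\ep(q-q')-\la=-u(1-\ep x)(1-\ep x').
\]
From now on, expansions in $1/\la$ are taken at fixed $x,x'$. The involution
\[
\vartheta:(x,x',\la)\mapsto(1/x',1/x,\la)
\]
fixes $q$ and $q'$, and it sends $(u,v)$ to $(-v,-u)$. We let it act on $H(X)\oplus H(X')\oplus H(S)$ through $\T$, $\T^{-1}$ and the identity.

\begin{proposition}\label{p:BF}
There are factorizations \eqref{normal} with
\[
\kappa_X=u+v,\qquad\kappa_{X'}=-(u+v),\qquad\kappa_S=\ep\sigma^{2r+2},
\]
in which curve classes are counted with $x^{h.\beta}$, $x'^{\,h'.\beta}$ and $\pm\sigma^{-c.\beta}$ respectively. The vectors $\tau_Y$ and $\mathbf T_Y$ are $O(1/\la)$. The coefficients of $B$ lie in $\C(x,x')[\la^{\pm1}]$, and $B$ is $\vartheta$-invariant.
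\end{proposition}

\begin{proof}
On both $X$ and $S$ we shall have an operator $\HH$ satisfying
\begin{equation}\label{cov}
\HH(L_\tau\vv)=L_\tau(z\p+p\,*_\tau)\vv
\end{equation}
for a derivation $\p$ and a vector $p$ depending on $\tau$. For a function $\chi(\HH,z)$ it follows that $e^{s\chi/z}L_{\tau_0}\vv_0=L_{\tau_s}\vv_s$, where
\begin{equation}\label{flow}
\frac{d\tau}{ds}=\chi(p\,*,0)1,\qquad
\frac{d\vv}{ds}=\frac{\chi(z\p+p\,*,z)-\chi(p\,*,0)}{z}\,\vv .
\end{equation}
This is checked by differentiating in $s$. No negative power of $z$ occurs in \eqref{flow}.

\emph{The component $X$.} Up to the Gaussian normalization, $q^{y/z}/G(y)$ is the stationary phase expansion of $\int e^{w/z}(q/w)^{y/z}\,dw/w$. The sum over $b$ in \eqref{IX} multiplies the integrand by $e^{qq'/wz}$. Expand the resulting integral at the critical point by setting $w=ue^{-\xi}$. We get
\[
K(y)=e^{(u+v)/z}\,x^{(\la+y)/z}\,(u+v)^{-1/2}\,e^{\Phi(y,z;u,v)/z},
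\]
where $e^{\Phi/z}$ is the normalized formal Gaussian integral
\[
\int\exp\frac{u(e^{-\xi}-1+\xi)+v(e^\xi-1-\xi)+y\xi}{z}\,d\xi .
\]
Thus $\Phi$ is a power series of order at least two in $(y,z)$, with coefficients in $\C[u,v,(u+v)^{-1}]$. It is homogeneous of degree one, and
\begin{equation}\label{sym}
\Phi(y,z;u,v)=\Phi(-y,z;v,u).
\end{equation}

Apart from the prefactor in \eqref{normal}, the series \eqref{IX} is therefore $e^{\Phi(\HH)/z}L^X\phi_X$. Here $\HH=h+zx\p_x$, with $u,v$ held fixed. Equation \eqref{cov} holds with $\p=x\p_x$ and $p=h+\p\tau$. Since $\Phi=O(1/\la)$, we can solve \eqref{flow} with $\chi=\Phi$ order by order in $1/\la$, starting from $(\tau_0,\vv_0)=(0,\phi_X)$. Each order is polynomial in $s$ and, by Lemma \ref{l:ext}, rational in $x,u,v$. At $s=1$ we obtain $\tau_X$ and $B_X\phi$. The operator $D'$ multiplies the integrand by $ve^\xi$. So $B_X(Vj\alpha)$ is obtained from $B_Xj\alpha$ by applying $v\,e^{(\Phi(\HH+z)-\Phi(\HH))/z}$ through \eqref{cov}.

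\emph{The component $X'$.} The same construction applies with $(x,u,v,\HH)$ replaced by $(x',-u,-v,-\HH)$. Under $\T$ and $x'=1/x$ the extremal products agree. The initial vectors agree too. For $j\alpha$ this is the identity $j'\T=j$. For $\Theta_-\gamma=\ep\Theta_+\gamma+j'\iota'\gamma$ it is
\[
\T(\f(x)\iota\gamma)=(1+\ep\f(1/x))\,\iota'\gamma .
\]
By \eqref{sym}, $\vartheta$ carries the flow on $X$ to the flow on $X'$. The extra operator for $Vj\alpha$ on $X'$ is $-u\,e^{(\Phi(-\HH-z)-\Phi(-\HH))/z}$ with parameters $(-u,-v)$, and it also corresponds to the one on $X$.

\emph{The component $S$.} Expand Stirling's series for large $\HH$. Up to a constant,
\[
\prod_i\frac1{G(\HH+f_i)G(f_i'-\HH)}
=\ep^{\HH/z}\,\HH^{-(r+1)-c_1(F)/z}\,(-\HH)^{-c_1(F')/z}\exp\Big(\frac1z\sum_{k\ge1}\chi_k\HH^{-k}\Big),
\]
where $\chi_k\in H(S)[z]$ has degree $k+1$, and the square of the constant is $\ep$. Up to a factor $\ep^{-\la/z}$, the operator $\ep^{\HH/z}$ changes $e^{(q+q')/z}$ into $e^{\ep(q+q')/z}$. On $S$ we have $L_\tau=e^{\tau/z}$. Equation \eqref{cov} holds with $\p=q\p_q-q'\p_{q'}$ and $p=\p\tau-\la$. We apply \eqref{flow} to
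\[
\chi=-(c+(r+1)z)\log(-\HH/\la)+\sum\chi_k\HH^{-k},\qquad \tau_0=\ep(q+q'),\quad \vv_0=1 .
\]
Initially $p=\sigma$. Write $z\p+p=\sigma+\mathcal N$. Functions of this operator are given by
\begin{equation}\label{taylor}
\chi(\sigma+\mathcal N)=\sum_{k\ge0}\frac{\chi^{(k)}(\sigma)}{k!}\mathcal N_k,\qquad
\mathcal N_0=1,\quad\mathcal N_{k+1}=\mathcal N_k\mathcal N+[\mathcal N_k,\sigma].
\end{equation}
This holds for polynomials by induction, hence for Taylor series at $-\la$. Each commutator with $\sigma$ lowers the order of a differential operator. So $\mathcal N_k=O(\la^{k/2})$ when $\mathcal N=O(1)$, and \eqref{taylor} converges in $1/\la$. Substitute
\[
\tau=\ep(q+q')-sc\log(-\sigma/\la)+\tilde\tau,\qquad\vv=(-\sigma/\la)^{-s(r+1)}\,\tilde\vv .
\]
The logarithms disappear from \eqref{flow}, and its right sides become $O(1/\la)$. Hence $\tilde\tau=O(1/\la)$ and $\tilde\vv=1+O(1/\la)$ have coefficients rational in $q,q',\la$. At $s=1$ they are $\tau_S$ and $B_S1$. The factors that we removed give $\kappa_S$ and $\pm\sigma^{-c.\beta}$. Applying $\phi_S(\HH)$ and $D'$ gives the rest of $B_S$. It is rational in $q,q',\la$, so it is $\vartheta$-invariant.
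\end{proof}

\subsection{Analytic continuation}

\begin{proposition}\label{p:cont}
The series $\Omega^X_{g,a}(\alpha)$ is rational in $x$, and it equals $\Omega^{X'}_{g,a}(\T\alpha)$ under $x'=1/x$.
\end{proposition}

\begin{proof}
Order the triples $(a,g,n)$ lexicographically, comparing classes by an ample degree. In a graph with an edge, every vertex has a smaller triple. Since $B$ is invertible, Proposition \ref{p:graph} determines the vertex classes recursively from $\Omega^M$, $B$ and $\eta$. These three are rational and $\vartheta$-invariant, by Lemma \ref{l:poly} and Proposition \ref{p:BF}. Hence so are the vertex classes. On $X$ and $X'$ they are
\[
(u+v)^{g-1}\big(\Omega^X_{g,a}+O(1/\la)\big),\qquad(-u-v)^{g-1}\big(\Omega^{X'}_{g,a}+O(1/\la)\big).
\]
Comparing the leading coefficients in $\la$ proves the claim.
\end{proof}

\section{The order of the pole}\label{s:pole}

We now put $x'=0$. Then $q'=v=0$, $q=\la x$ and $\sigma=-\la t$. Since $h'$ is ample, $V$ is positive on every curve that meets $X'$. So $\Omega^{M^\circ}$ is the coefficient of $q'^0$ in $\Omega^M$, minus the contribution of constant maps to $X'$. By Lemma \ref{l:poly},
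\begin{equation}\label{regular}
\text{every $\la$-coefficient of $\Omega^{M^\circ}_{g,a}$ is a Laurent polynomial in $x$.}
\end{equation}
The Birkhoff factor of $M^\circ$ is $B_X\oplus B_S$ at $x'=0$, restricted to the classes $j\alpha$ and $\Theta_-\gamma$. We regard it as an endomorphism of $H(X)\oplus H(S)$.

\subsection{Estimates on the Birkhoff factor}
Give $\la$ weight $2$ and $z$ weight $0$, so that $\sigma^{\pm1}$ has weight $\pm1$. The tensor
\[
\eta^{-1}=\la\eta_X^{-1}\oplus\ep\sigma^{2r+2}\eta_S^{-1}
\]
has weight at most $2r+2$. On the source of $B$, give $j\alpha$ weight $k(\alpha)$ and $\Theta_-\gamma$ weight $r+1$.

We also need a decreasing filtration, which we call \emph{depth}. Every class has depth at least $0$. For $e\ge1$, the classes of depth at least $e$ in $H(X)$ are
\[
i_*\big(H^{\ge e-1}(S)\cdot H(Z)\big).
\]
Classes outside $i_*H(Z)$ have depth $0$. On $H(S)$, depth is degree. The depths of $j\alpha$ and $\Theta_-\gamma$ are those of $\alpha$ and $\gamma$. For degree reasons, a nonzero $\iota\gamma$ has depth exactly $\deg\gamma+1$.

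\begin{lemma}\label{l:B}
All coefficients of $\tau_Y$, $B$ and $E$ lie in $\Lambda$, and the following hold.
\begin{enumerate}
\item $\tau_Y$, $\mathbf T_Y$, $B$ and $E$ have weight at most $0$.
\item $B_X\phi=\phi_X+O(1/\la)$, and the block $H(X)\to H(X)$ of $E$ is $O(1/\la)$.
\item $B$, $E$ and the extremal operations do not lower the total depth. The block $H(S)\to H(X)$ of $E$ raises it by at least one.
\item If $k(\alpha)=0$, these maps commute with multiplication by $\alpha\oplus\alpha_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\tau$ has weight at most $0$. By Lemma \ref{l:ext}, the operator $z\p+p\,*$ on $X$ has weight at most one. A monomial $\HH^kz^l\la^{1-k-l}$ of $\Phi$ then has weight at most $2-k-2l\le0$, because $k+l\ge2$. By induction on the order in $1/\la$, the flow \eqref{flow} keeps the weight of $\tau$ at most $0$ and does not raise the weight of $\vv$.

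On $S$, if $\tilde\tau$ has weight at most $0$, then $\mathcal N_k$ has weight at most $k$. After the logarithm is removed, every term of \eqref{taylor} has weight at most $0$. The same induction applies to $\tilde\tau$ and $\tilde\vv$. The operator $\phi_S(\HH)$ adds at most its degree in $\HH$. This proves (1), except for $E$.

The construction also gives
\[
B=B_0\big(1+O(1/\la)\big),\qquad B_0=\begin{pmatrix}1&\f\iota\\0&\sigma^{r+1}\end{pmatrix}.
\]
Since $\f\iota\gamma$ has weight at most $r+1$, both $B_0$ and $B_0^{-1}$ have weight at most $0$. The geometric series gives the same bound for $B^{-1}$, hence for $E$. The first row of $B_0$ and the first column of $B_0^{-1}$ do not involve $\la$, and (2) follows.

The class $e(N_{Z/X})=(A'-\ep A)(h)$ has coefficients in $H^{\ge1}(S)$. So if $\alpha$ has depth at least $e$, the polynomial $\alpha_S$ has coefficients in $H^{\ge e}(S)$. Hence cup products do not lower the total depth. Neither do the quantum corrections, which are push-forwards from $Z$ of $H(S)$-multilinear expressions in the restrictions to $Z$. Thus the flows preserve the filtration, and the upper right block of $B$ raises it by one. Matrices with these two properties form an algebra that contains $B_0^{\pm1}$. This proves (3). The same $H(S)$-linearity gives (4).
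\end{proof}

\subsection{The induction}

\begin{proposition}\label{p:pole}
\begin{enumerate}
\item[(A)] $\Omega^X_{g,a}(\alpha)$ has coefficients in $\Lambda$, and its pole at $t=0$ has order at most $N$.
\item[(B)] Suppose $a\ne0$, $\delta(a)=r-1$, and $k(\alpha_i)=0$ for all $i$. Then $\Omega^X_{0,a}(\alpha,\iota\gamma)$ vanishes at $t=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $g$ plus an ample degree of $a$, for all $n$ at once. The case $(g,a)=(0,0)$ is Lemma \ref{l:ext}. Insertions are taken homogeneous.

\emph{Step 1: bounds for vertices.} For $g\ge1$, (A) says that $\Omega^X_{g,a}$ has weight at most $2r(g-1)+\delta(a)$. With its factor $\la^{g-1}$, a vertex on $X$ then has weight at most
\begin{equation}\label{vertex}
(2r+2)(g-1)+\delta(a).
\end{equation}
A vertex on $S$ satisfies \eqref{vertex} in every genus, because $-c.\beta\le\delta(a)$ for each effective class $\beta$ of $S$ over $a$. The insertions $\tau_Y$ and $\mathbf T_Y$ do not affect these bounds.

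For $g=0$ we claim that (A) and (B) bound the weight of the \emph{operation} by $\delta(a)$. For $a=0$ this is Lemma \ref{l:ext}. For $a\ne0$, put $m=\sum k(\alpha_i)+\delta(a)\ge r-1$. By (A), the pole of $\Omega^X_{0,a}(\alpha,T_\mu)$ has order at most $\max(0,m-r)$. If $m\ge r$, the output thus has weight at most $m$. If $m=r-1$, choose the basis $T_\mu$ adapted to the subspace $\iota H(S)$. When $T_\mu\notin\iota H(S)$, we have $\rho T^\mu=0$ and so $k(T^\mu)\le r-1$. When $T_\mu\in\iota H(S)$, (B) supplies the missing unit. This proves the claim.

\emph{Step 2: the coefficient of $\la^{g-1}$.} Apply Proposition \ref{p:graph} to $M^\circ$, with insertions $\phi_i$ of the form $j\alpha$ or $\Theta_-\gamma$ and of weights $k_i$. By Lemma \ref{l:B}(2), a graph with $e$ edges and all vertices on $X$ is $O(\la^{g-1-e})$. Such graphs therefore contribute exactly
\[
\Omega^X_{g,a}\big((\phi_1)_X,\dots,(\phi_n)_X\big)
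\]
to the coefficient of $\la^{g-1}$.

Now consider a graph with a vertex on $S$, and suppose that its vertices on $X$ obey the bounds of Step 1. Choose a spanning tree rooted at a vertex on $S$. Combine each genus zero vertex on $X$ with the factor $\eta^{-1}$ of its edge towards the root. The pair is an operation. Its weight is at most the value of $\delta$ on the class of the vertex, which is the sum of \eqref{vertex} and $2r+2$. So we may count \eqref{vertex} for every vertex and $2r+2$ for every edge. By Lemma \ref{l:B}(1) and the superadditivity of $\delta$, the graph has weight at most
\[
(2r+2)(g-1)+\delta(a)+\sum k_i .
\]
Only finitely many terms contribute to the coefficient of $\la^{g-1}$, since $\tau_Y$ and $\mathbf T_Y$ are $O(1/\la)$. Together with \eqref{regular} this shows that
\begin{equation}\label{bound}
\Omega^X_{g,a}\big((\phi_i)_X\big)\ \text{has weight at most}\ \max\Big(0,\ 2r(g-1)+\delta(a)+\sum k_i\Big).
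\end{equation}
With $\phi_i=j\alpha_i$ this is (A). In the situation of (B), add the insertion $\Theta_-\gamma$. The bound becomes $-2r+(r-1)+(r+1)=0$. So $\f\cdot\Omega^X_{0,a}(\alpha,\iota\gamma)$ has no pole at $t=0$, which is (B).

\emph{Step 3: vertices of full genus and class.} The induction hypothesis covers every vertex in Step 2, except a vertex on $X$ of genus $g$ and class $a$. For it we use a second induction. Fix a bound $o$ on the number of odd insertions. We prove (A) and (B) together by descending induction on the total depth of the tuple $\alpha$, respectively $(\alpha,\iota\gamma)$.

Insertions of the unit can be removed by the fundamental class axiom. A class of degree $d\ge1$ has depth at most $d-1$, and a class of degree $1/2$ has depth $0$. The virtual dimension $\nu$ without markings depends only on $(g,a)$, since $K_X.\ell=0$. Hence $\Omega^X_{g,a}$ vanishes on tuples of total depth greater than $\nu+o/2$. This starts the induction.

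Consider a graph having both a vertex on $S$ and a vertex on $X$ of genus $g$ and class $a$. It is a tree, and all the branches at the latter vertex are extremal. Each branch feeds one class into that vertex, and the number of odd insertions does not increase. By Lemma \ref{l:B}(3), the depth of this class is at least the total depth of the legs on the branch. It is larger by at least one if the branch has a vertex on $S$. So in the proof of (A), the vertex is evaluated only on tuples of strictly larger depth.

In the proof of (B), this gain of one only makes up for the difference between $\Theta_-\gamma$ and $\iota\gamma$. We may assume $\deg\alpha_i>0$ for all $i$. By stability, a branch with a vertex on $S$ has at least two legs, so it carries some $\alpha_i$. By Lemma \ref{l:B}(4), its output is $\alpha_i$ times the output obtained by replacing $\alpha_i$ with $1$. The latter output lies in $i_*H(Z)$, where multiplication by $\alpha_i$ raises depth by $\deg\alpha_i$. This exceeds the depth of $\alpha_i$. So again only tuples of strictly larger depth occur.

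Choose homogeneous bases adapted both to depth and to the filtration used in Step 1. The latter is given by $k$ at an incoming half-edge, and by $\iota H(S)$ at the outgoing half-edge of a genus zero vertex. Two filtrations can always be split simultaneously. Setting the vertex equal to zero on the basis tuples that do not occur leaves the graph unchanged. The remaining components satisfy (A) and (B) by the second induction. The bounds of Step 1 were proved component by component, so they hold for this vertex. This justifies \eqref{bound}.
\end{proof}

\section{Orbifold master space and the final proof}\label{s:gerbe}

We now drop the assumption that some line bundle has degree one on $\ell$.

\subsection{The orbifold}
Fix $\beta$ as in Theorem \ref{main}. If $a=0$ we may assume $\beta\in\Z\ell$, since otherwise all the classes vanish. Choose a \emph{rational} divisor class $h$ such that $h.\ell=1$, $h.\beta\in\Z$, and $h'$ is ample. The last two conditions are achieved by subtracting a large rational multiple of an ample class of $\bar X$. The classes over $a$ of integral $h$-degree form exactly the coset $\beta+\Z\ell$.

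Let $mh$ be the class of a line bundle. The fibers of $\pi$ are simply connected, and the degree on them is divisible by $m$. So this line bundle has an $m$-th root \'etale locally over $\bar X$, and two roots are locally isomorphic, uniquely up to $\mu_m$. The quotients of the local master spaces by $\mu_m\subset\C^\times$ therefore glue to a smooth Deligne--Mumford stack $\mathcal M$ with projective coarse space. Its fixed components are root gerbes over $X$, $X'$ and $S$. The normalized bundles $F,F'$ now live on the gerbe over $S$, and $c$ is unchanged.

The sectors of $\mathcal M$ are indexed by $\theta\in\frac1m\Z\cap[0,1)$. For $\theta\ne0$ the sector is the fixed locus, and its three components have ages $\theta$, $1-\theta$ and $r+1$. We denote its classes by $e_X\alpha$, $e_{X'}\alpha'$ and $e_S\gamma$.

Lemma \ref{l:poly} holds with fractional exponents, and the proof of Proposition \ref{p:graph} applies to Chen--Ruan cohomology. We need two known results.
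\begin{itemize}
\item In orbifold quantum Riemann--Roch \cite{Ts}, a normal Chern root $y$ of age $\theta'$ contributes $G(y-\theta'z)$ to $\Delta_Y$.
\item Consider the gerbe of $m$-th roots of a line bundle on $Y$, with tautological root $\mathcal L$. Its virtual classes push forward to those of $Y$ times a positive constant independent of $\beta$, provided $\mathcal L.\beta$ is congruent modulo $\Z$ to the sum of the ages of $\mathcal L$ at the markings. Otherwise the moduli space is empty \cite{AJT}.
\end{itemize}
In particular, each sector of a fixed gerbe has the extremal fundamental solution $L^Y_\tau$. Extremal curves with untwisted markings lift to the local master spaces. So the computations of \S\S\ref{s:master}--\ref{s:BF} are unchanged for $\theta=0$. It remains to compute $B$ in the twisted sectors, which occur on edges.

\subsection{Twisted sectors}

\begin{lemma}\label{l:twist}
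For $\theta\neq0$, let $q^{-\theta}e_X\alpha$, $e_S\gamma$ and $q'^\theta e_{X'}\T\alpha$ play the roles of $j\alpha$, $\Theta_-\gamma$ and $Vj\alpha$. Then $\Delta_Y^{-1}I|_Y$ in the sector $\theta$ is obtained from the untwisted one by the substitution $\la\mapsto\la-\theta z$.
\end{lemma}

\begin{proof}
We claim that
\begin{align*}
U*e_X\alpha&=e_X(\la+h)\alpha+q^\theta e_S\rho\alpha+(qq')^\theta e_{X'}\T\alpha,&
V*e_X\alpha&=(qq')^\theta e_{X'}\T\alpha,\\
U*e_S\gamma&=q^{1-\theta}e_X\iota\gamma+\ep q\,e_S\gamma ,
\end{align*}
together with the three formulas obtained by exchanging the two sides and replacing $\theta$ by $1-\theta$.

We count dimensions as in Lemma \ref{l:quantum}. The ages determine $(b,b')$ modulo $\Z^2$. From $X$ to $X$, the two-point class has dimension $\dim X-1+b+b'$. It can be nonzero only if $b+b'=1$. Then it lies on $Z\times_SZ$, of dimension $\dim X-1$, so it vanishes. From $X$ to $X'$ only the lowest degree $(\theta,\theta)$ contributes, and it gives a multiple of the graph. From $X$ to $S$ and from $S$ to $X$ only $(\theta,0)$ and $(1-\theta,0)$ contribute, and they give multiples of $[Z]$.

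In these three cases the general curve is the unobstructed cyclic cover of an orbit closure $[P^1/\mu_m]$, of coarse degree $mb$. The coefficient is $b\cdot(mb)^{-1}\cdot m=1$. The three factors come from the divisor, the automorphisms and the pairing.

From $S$ to $S$ only $b+b'=1$ contributes, and it gives a constant. The $e_S$ component of $V*(U*e_X\alpha)=U*(V*e_X\alpha)$ shows that the constant in $V*$ is $\ep$, because $\rho'\T=-\ep\rho$ and $\rho(h^r)=1$. The constant in $U*$ is $\ep$ by symmetry. This proves the claim.

Put $\hat\la=\la-\theta z$ and define $\Theta_+=\ep\Theta_-+j\iota$. Substituting the six formulas shows that \eqref{system} holds with $\hat\la$ in place of $\la$, and that $I(Vj\alpha)=D'I(j\alpha)$. The leading terms are the untwisted ones at $\hat\la$, divided by $1$ on $X$, by $h'-\hat\la$ on $X'$, and by $A(-\hat\la)$ on $S$. By the uniqueness in Lemma \ref{l:solve}, the same is true of the full solutions.

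A normal root $y$ of weight $\la$ has age $\theta$ and contributes $G(\hat y)$, where $\hat y$ is its value at $\hat\la$. A root of weight $-\la$ has age $1-\theta$ and contributes $G(\hat y-z)=G(\hat y)/\hat y$. These denominators cancel the ones just found.
\end{proof}

At fixed $q,q'$, the substitution replaces $K(y)$ by $K(y-\theta z)$ in \eqref{IX}, and $\HH$ by $\HH+\theta z$ in \eqref{IS}. On $X$ this multiplies the solution by
\[
x^{-\theta}\,e^{(\Phi(\HH-\theta z)-\Phi(\HH))/z},
\]
with $\HH+z$ in place of $\HH$ for $Vj\alpha$. On $X'$ we get $x'^\theta$ times the $\vartheta$-conjugate exponential. On $S$ the polynomial $\phi_S$ is shifted, and the solution is multiplied by a root of unity times a series $1+O(1/\HH)$ with coefficients in $H(S)[z]$.

Move the scalars $x^{-\theta}$, $x'^\theta$ and the root of unity into the vertices. A vertex on $X$ then counts a class $\beta_1$ with $x^{h.\beta_1-\sum\theta_i}$. The exponent is an integer, and $\beta_1$ runs over one coset of $\Z\ell$. The same holds on $X'$. On twisted sectors $\eta^{-1}$ acquires the factors $x$ on $X$, $1/x'$ on $X'$, and a constant on $S$. These factors respect $\vartheta$, and those on $X$ and $S$ have weight zero.

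The remaining operators are functions of $\HH$ of the form $1+O(1/\la)$, and they have weight at most $0$ at $x'=0$. They act through \eqref{cov}. So Proposition \ref{p:BF} and Lemma \ref{l:B} hold in every sector.

\begin{proof}[Proof of Theorem \ref{main}]
In the bases of Lemma \ref{l:twist}, the exponents of $q$ and $q'$ in $\Omega^{\mathcal M}$ are integers. The proof of Proposition \ref{p:cont} therefore applies. With untwisted insertions it identifies the two series in the theorem as rational functions.

The proof of Proposition \ref{p:pole} applies as well. Its statement for a given coset of $\Z\ell$ does not depend on $h$, so we run the first induction over all cosets at once. This covers the vertices of smaller genus or class, whatever their sectors. In Step 3 the branches are extremal trees with untwisted legs. All their edges are then untwisted, so the vertex of full genus and class involves only the original coset.

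Thus multiplication by $(1-\ep x)^N$ turns both series into the same Laurent polynomial. Its constant coefficient gives \eqref{finite}.
\end{proof}

\section{Examples attaining the bound}\label{s:ex}

For an Atiyah flop of threefolds with $a=0$ and $n$ divisor insertions, the multiple cover formula gives a pole of order $2g-2+n$, which is $N$. To prove Theorem \ref{sharp} we use split local models.

\subsection{The quantum ring}
Take $S=P^s$ with $s+1-e>2r+1$, and $F=\OO^{r+1}$, $F'=\OO^r\oplus\OO(-e)$. Let $X=P_Z(\OO(-1)\otimes F'\oplus\OO)$. Let $p,h$ be the hyperplane classes of $Z=P^s\times P^r$, let $\xi$ be the divisor at infinity, and put $b=\xi-h-ep$. The classes $p,h,\xi$ generate the nef cone. The dual curve classes are a line of $P^s$ in $Z$, the class $\ell$, and a line in a fiber of $X\to Z$. Call their Novikov variables $Q,x,y$.

If $a$ has degrees $d_1,d_2$ against $p,\xi$, then $\delta(a)=ed_1+(r-1)d_2$. Indeed, this linear function bounds $w$ on every curve, and equality is attained on unions of the two kinds of lines.

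The variety $X$ is toric, with $c_1(X)=(s+1-e)p+(r+2)\xi$. The terms of its $I$-function in degrees $d\ell$ with $d>0$ are divisible by $(\xi-h)^rb$, and all other nonzero degrees have $c_1\ge3$. So the mirror map is trivial. By the toric mirror theorem \cite{Gi}, the full small quantum ring over $\C(x)[Q,y]$ is defined by
\[
R_1=p^{s+1}-Qb^e,\qquad R_2=h^{r+1}-x(\xi-h)^rb,\qquad R_3=\xi(\xi-h)^rb-y .
\]

The cup products $h^k$, for $k\le r$, and $\zeta=\xi h^r(\xi-h)^r$ equal the corresponding quantum products. To see this, apply the corresponding differential operator to the $I$-function, and check that the terms of nonzero degree are $O(1/z)$. For $h^k$ this follows from homogeneity and the factor $(\xi-h)^rb$. For $\zeta$, the terms $x^d$ vanish because $\xi(\xi-h)^rb=0$. The terms $x^dy$ are homogeneous of degree $r-1$. They are divisible by $h^r$ if $d=0$, and by $(\xi-h)^r$ if $d\ge1$. All other terms have negative degree. Note that $k(\zeta)=k(p)=0$.

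The Poincar\'e pairing is the residue pairing of $(R_1,R_2,R_3)$. Indeed, homogeneity determines it up to a function of $x$, and both pairings take the value $1$ on $p^s\zeta$. The handle element is therefore the Jacobian $\mathcal J=\det\p(R_1,R_2,R_3)/\p(p,h,\xi)$. By the splitting axioms, the genus $g$ class paired with the point class of the moduli space of curves is
\begin{equation}\label{res}
\operatorname{Res}\frac{\mathcal J^g\prod\alpha_i\;dp\,dh\,d\xi}{R_1R_2R_3}.
\end{equation}
A simple common zero of the $R_i$ contributes $\mathcal J^{g-1}\prod\alpha_i$.

\subsection{The leading pole}

\begin{proof}[Proof of Theorem \ref{sharp}]
Insert $h^{k_1},\dots,h^{k_n}$, then $d_2$ copies of $\zeta$, and then $l$ copies of $p$, where
\begin{equation}\label{l}
l+\sum k_i+(r-1)d_2+(g-1)(s+2r+1)=(s+1-e)d_1 .
\end{equation}
Substitute $Q=Q_0t^e$ and $y=y_0t^{r-1}$, with $Q_0,y_0$ indeterminates, and solve $R_1=R_2=R_3=0$ in Puiseux series in $t$.

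Consider a solution with $|p|\ge1$ in the $t$-adic norm. Then $R_1$ gives $|b|\ge|p/t|$. Next, $R_2$ gives $|h|=|b|$, and $R_3$ gives $|\xi|<1$. Returning to $R_2$, we find $th\sim ep$. So $R_1$ gives $p^{s+1-e}\sim(-e)^eQ_0$. By Hensel's lemma in the variables $p$, $th$ and $\xi/t^{2r}$, there are exactly $s+1-e$ such solutions, and they are simple. At each of them
\[
h\sim\frac{ep}t,\qquad\zeta=\frac{yh^r}b\sim-y_0(ep)^{r-1},\qquad\mathcal J\sim\ep(s+1-e)\,t\,p^sh^{2r+1}.
\]
By \eqref{l}, their total contribution to \eqref{res} has leading term
\[
C\,Q_0^{d_1}y_0^{d_2}\,t^{-2r(g-1)-\sum k_i},\qquad C\ne0 .
\]

On the complementary factor of the quantum ring, all eigenvalues of $p$ have norm less than one. Its contribution tends to zero $t$-adically as $l\to\infty$. So it does not affect the leading term when $d_1$ is large. Hence the coefficient of $Q^{d_1}y^{d_2}$ in \eqref{res} has a pole of order exactly
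\[
2r(g-1)+\sum k_i+ed_1+(r-1)d_2=N .\qedhere
\]
\end{proof}

\end{document}
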